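\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bd}{\mathbf}
\newcommand{\frk}{\mathfrak}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\sco}{\mathrm{sc}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
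\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{On the Multiplicities and Self-Duality of Distinguished Representations of Galois Symmetric Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields, let $\bd H$ be a connected reductive group over $F$, and let $\theta$ be the Galois involution of $\bd H(E)$. We show that for every stable combination of discrete series of $\bd H(E)$, the multiplicity of $\bd H(F)$-periods, summed over an explicit finite group of quadratic characters, equals the $\theta$-twisted Frobenius--Schur indicator.

We deduce the conjecture of Lapid and Prasad for all $p$-adic Galois pairs: if $\pi$ is a distinguished irreducible representation, then $\pi\circ\theta$ and the contragredient of $\pi$ lie in the same packet. This holds for any system of packets with stable characters, and unconditionally for the packets defined by Fargues--Scholze parameters. There is no restriction on the group or on $p$.
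\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a reductive group over a local field, $\theta$ an involution of $G$, and $H=G^\theta$. An irreducible representation $\pi$ of $G$ is called distinguished if it has a non-zero $H$-invariant functional. The classical tool for studying such representations is the Gelfand--Kazhdan method. When it applies, it shows that the functional is unique up to a scalar, and that $\pi^\theta:=\pi\circ\theta$ is isomorphic to the contragredient $\pi^\vee$.

The method requires the closed double cosets of $H$ to be preserved by $g\mapsto\theta(g)^{-1}$. Pairs with this property are called good in \cite{AG09} and stable in \cite{Car15}. Carmeli \cite{Car15} described the cohomological obstruction to stability, and showed that it often fails to vanish over $p$-adic fields. For example, for a quadratic extension $E/F$ the pair $(SL_n(E),SL_n(F))$ is stable, and is a Gelfand pair, only for odd $n$. The following statement is expected to hold for all pairs, stable or not (see \cite{LR03,Pra15,Gla18}).

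\begin{conjecture}[Lapid, Prasad]\label{conj}
If $\pi$ is distinguished, then $\pi^\theta$ and $\pi^\vee$ belong to the same $L$-packet.
\end{conjecture}

The conjecture originates in the case of \textbf{Galois pairs}, where $G=\bd H(E)$, $H=\bd H(F)$ and $\theta$ is the Galois involution. For $E/F=\CC/\mathbb R$ it was proved by Glazer \cite{Gla18}. Over $p$-adic fields it is known for particular groups, such as $\bd H=GL_n$ \cite{Fli91} and unitary groups \cite{FLO12}, and there are results for regular supercuspidal representations \cite{Zha20}. Beuzart-Plessis and Wan \cite{BW23} obtained a statement of this kind for discrete packets of symplectic and special orthogonal groups, by transfer to $GL_n$.

In this paper we treat all $p$-adic Galois pairs at once. The key is an identity between multiplicities and Frobenius--Schur indicators.

For a character $\chi$ of $H$ put $m(\pi,\chi)=\dim\Hom_H(\pi,\chi)$. Let $\XX$ be the finite group of characters of $H$ which are trivial on norms from $G$; see Section~\ref{sec:not}. It is trivial if $\bd H$ is simply connected or unitary, and has order two for $GL_n$. Next, consider bilinear forms $b$ on $\pi$ with
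\[b(\pi(g)v,\pi(\theta(g))w)=b(v,w).\]
A non-zero one exists exactly when $\pi^\theta\cong\pi^\vee$, and it is then unique up to a scalar. The \textbf{indicator} $\eps(\pi)$ is $1$ if this form is symmetric, $-1$ if it is skew-symmetric, and $0$ if it does not exist.

\begin{theorem}\label{thm:A}
Let $\pi_1,\dots,\pi_k$ be discrete series of $G$, and let $a_1,\dots,a_k\in\CC$ be such that the character $\sum a_i\Theta_{\pi_i}$ is stable. Then
\[\sum_i a_i\sum_{\chi\in\XX}m(\pi_i,\chi)=\sum_i a_i\,\eps(\pi_i).\]
\end{theorem}

For $k=1$ this says that stability of the representation can replace stability of the pair.

\begin{corollary}\label{cor:A}
Let $\pi$ be a discrete series with stable character. Then $\pi^\theta\cong\pi^\vee$ if and only if $m(\pi,\chi)\neq0$ for some $\chi\in\XX$. In this case $\chi$ is unique, $m(\pi,\chi)=1$ and $\eps(\pi)=1$.
\end{corollary}

This is a $p$-adic counterpart of a theorem of Prasad on finite groups \cite{Pra99}.

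$L$-packets have not been constructed for all groups. We therefore work with any \textbf{system of packets}, that is, a compatible partition of the discrete series of the Levi subgroups into sets carrying stable characters (Definition~\ref{def:pack}). It is extended to all irreducible representations by the Langlands classification. Stability and these compatibilities are among the properties required of $L$-packets. The fibers of the parametrization of Fargues and Scholze \cite{FS21} form a system of packets for every group (Theorem~\ref{thm:FS}).

\begin{theorem}\label{thm:B}
Let $(G,H,\theta)$ be a $p$-adic Galois pair, and let $\pi$ be an irreducible smooth representation of $G$ with $m(\pi,\chi)\ne0$ for some $\chi\in\XX$.
\begin{itemize}
\item For every system of packets, $\pi^\theta$ and $\pi^\vee$ lie in the same packet.
\item In particular, $\pi^\theta$ and $\pi^\vee$ have the same Fargues--Scholze parameter.
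\end{itemize}
\end{theorem}

We do not treat involutions which are not Galois. Nor do we prove the finer conjectures of \cite{Pra15}, which describe each $m(\pi,\chi)$ in terms of base change.

\subsection{Outline of the Method}

For a finite group the indicator is the average of $\Theta_\pi(g\theta(g))$ over $G$, and $m(\pi,1)$ is the average of $\Theta_\pi$ over $H$. The idea of comparing the two through the norm map comes from the theory of finite groups of Lie type \cite{Gow84,KM90,Pra99}.

Over a $p$-adic field, Beuzart-Plessis \cite{BP18} expressed $m(\pi,\chi)$ as an integral of $\Theta_\pi$ over the elliptic classes of $H$. We prove a parallel formula for $\eps(\pi)$, as an integral of $\Theta_\pi(g\theta(g))$ over elliptic twisted classes. It is of the same type as the twisted multiplicity formulas of \cite{BW23}, but our proof uses no trace formula. We compute $\eps(\pi)$ as a Lefschetz number on the Schneider--Stuhler complex \cite{SS97}. The individual terms of this alternating sum need not converge as the level grows. We show that the sum, localized near a singular element, does not depend on how it is truncated. It is therefore homogeneous, and homogeneity rules out singular contributions, as in \cite{Wal10,BP18}.

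The two integrals run over different rational conjugacy classes. A computation in Galois cohomology shows that they give proportional weights to the stable classes of norms, and Theorem~\ref{thm:A} follows. Since multiplicities are non-negative, a distinguished discrete series forces some member of its packet to have a non-zero indicator. An argument with exponents then extends the result to all irreducible representations.

\subsection{Structure of the Paper}

Sections 2 and 3 fix notation and recall known results. In Section 4 we prove the character formula for the indicator. In Section 5 we count conjugacy classes and prove Theorem~\ref{thm:A}. In Section 6 we discuss packets, and in Section 7 we prove Theorem~\ref{thm:B}.

\section{Definitions and Notation}\label{sec:not}

\begin{itemize}
\item $F$ is a finite extension of $\mathbb Q_p$, with ring of integers $\mathcal O$, uniformizer $\varpi$ and absolute Galois group $\Gamma$. We fix a character $\psi$ of $F$ which is trivial on $\varpi\mathcal O$ but not on $\mathcal O$.
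\item Algebraic groups over $F$ are denoted by bold letters, their $F$-points by ordinary letters, and their Lie algebras by Gothic letters. $\bd H_\sco$ is the simply connected cover of the derived group of $\bd H$. For a maximal torus $\bd T\subseteq\bd H$, its preimage in $\bd H_\sco$ is $\bd T_\sco$.
\item $\bd H$ is connected reductive, $E/F$ is quadratic, and $\bd G=\Res_{E/F}\bd H_E$, with Galois involution $\theta$. In $G\rtimes\langle\theta\rangle$ we have $(g\theta)^2=g\theta(g)$. We call this element a \textbf{norm}.
\item $D^G$ and $D^H$ are the absolute values of the Weyl discriminants. On $H$ we have $D^G=(D^H)^2$.
\item A \textbf{discrete series} is an irreducible unitary representation which is square-integrable modulo the center. Its formal degree is $d(\pi)$ and its character is $\Theta_\pi$.
\item A function on the strongly regular elements of $G$ is \textbf{stable} if it takes equal values on elements conjugate under $\bd G(\bar F)$.
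\item $\bd A$ is the maximal split central torus of $\bd G$, and $\bd A_H$ is that of $\bd H$. We put
\[\Lambda^\pm=\{\lambda(\varpi):\lambda\in X_*(\bd A),\ \theta\lambda=\pm\lambda\},\qquad \Lambda=\Lambda^+\Lambda^-,\qquad \Lambda'=\{a^2:a\in\Lambda^+\}.\]
Then $\Lambda$ is cocompact in $A$, the groups $\Lambda^+$ and $\Lambda'$ are cocompact in $A_H$, and $\Lambda'=\{a\theta(a):a\in\Lambda\}$.
\end{itemize}

Let $H^\ab$ be the quotient of $H$ by the image of $H_\sco$, and define $G^\ab$ similarly. For every maximal torus $\bd T$ of $\bd H$, the group $H^\ab$ is the hypercohomology group $\HH^0(F,[\bd T_\sco\to\bd T])$, and $G^\ab$ is the same group over $E$ \cite{Bor98,Lab99}. Corestriction gives a homomorphism $N:G^\ab\to H^\ab$, functorial in $\bd H$. On $\bd T(E)$ it is induced by $t\mapsto t\theta(t)$.

\begin{definition}
$\XX$ is the group of characters of $H^\ab/N(G^\ab)$, viewed as characters of $H$.
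\end{definition}

The group $\XX$ is finite and killed by $2$. Its elements are trivial on $\Lambda'$ and on unipotent elements.

\section{Preliminaries on Characters and Buildings}

This section contains no new results.

\subsection{Characters}

For a measure $\mu$ on the dual of a Lie algebra, put $\hat\mu(X)=\int\psi(\langle\xi,X\rangle)d\mu(\xi)$, in the sense of distributions. A \textbf{quasi-character} is an invariant function $\Theta$ on the regular elements of $G$ with the following property. For every semi-simple $\gamma$, with centralizer $\frk m$ in $\frk g$, we have
\begin{equation}\label{eq:germ}
\Theta(\gamma e^X)=\hat\mu(X)
\end{equation}
on an invariant neighborhood of $0$ in $\frk m$. Here $\mu$ is a linear combination of the invariant measures on the nilpotent orbits in $\frk m^*$. It is a Radon measure, uniquely determined by $\Theta$ and $\gamma$.

We use the following facts \cite{HC99}, \cite[\S4]{Wal10}. Characters of representations of finite length are quasi-characters. For every quasi-character, $(D^G)^{1/2}\Theta$ is locally bounded. Let $\mu_k$ be the part of $\mu$ carried by the orbits of dimension $k$. Then $\mu_k(\lambda S)=|\lambda|^{k/2}\mu_k(S)$ for $\lambda\in(F^\times)^2$. Moreover, there is a quasi-character supported in a small invariant neighborhood of $\gamma$ whose expansion at $\gamma$ is $\hat\mu_k$.

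Let $\Phi$ be an invariant function on the strongly regular elements of $G$ which is invariant under translation by $\Lambda'$. For $\chi\in\XX$ put
\[m_\chi(\Phi)=\sum_T|W(H,T)|^{-1}\int_{T/\Lambda'}D^H(\gamma)\Phi(\gamma)\chi(\gamma)^{-1}d\gamma .\]
Here $T$ runs over the conjugacy classes of elliptic maximal tori of $H$, and $d\gamma$ has total mass $1$.

\begin{theorem}[Beuzart-Plessis \cite{BP18}]\label{thm:BP}
If $\pi$ is a discrete series of $G$ on which $\Lambda'$ acts trivially, then $m(\pi,\chi)=m_\chi(\Theta_\pi)$.
\end{theorem}

In \cite{BP18} the central character of $\pi$ is assumed to agree with $\chi$ on $A_H$. If it does not, both sides vanish. We also recall that, by the properties of Kottwitz's Euler--Poincar\'e function \cite[\S2]{Kot88},
\begin{equation}\label{eq:EP}
m_1(1)=1,\qquad m_\chi(1)=0\ \text{ for }\chi\neq1 .
\end{equation}

\subsection{The Building}

Let $\BB$ be the reduced Bruhat--Tits building of $G$. The group $G\rtimes\langle\theta\rangle$ acts on it, and $\bar G:=G/\Lambda$ acts properly and cocompactly. For $x\in\BB$ we have the Moy--Prasad lattices $\frk g_{x,r}\supseteq\frk g_{x,r+}$ and groups $G_{x,r+}$ \cite{MP94}. The annihilator of $\frk g_{x,r+}$ with respect to $\psi$ is $\frk g^*_{x,-r}$, and $\frk g^*_{x,r+1}=\varpi\frk g^*_{x,r}$. For $X\in\frk g$ and $\xi\in\frk g^*$, the sets $\{x:X\in\frk g_{x,0}\}$ and $\{x:\xi\in\frk g^*_{x,0}\}$ are closed and convex. For large $r$, the exponential maps $\frk g_{x,r+}$ onto $G_{x,r+}$ for every $x$, and it preserves Haar measures.

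We triangulate $\BB$ equivariantly, so that these objects, for integral $r$, are constant on open simplices. We also require that an element preserving a simplex fixes it pointwise. We write $\frk g_{\sigma,r}$ for the lattice attached to the interior of $\sigma$, and put
\[K_{\sigma,n}=G_{\sigma,2n+},\qquad(-1)^\sigma=(-1)^{\dim\sigma}.\]

\begin{theorem}[{\cite[Theorem II.3.1]{SS97}, \cite{BS20}}]\label{thm:SS}
Let $\pi$ be an irreducible representation of $G$. For large $n$, the chain complex of $\BB$ with coefficients $\sigma\mapsto\pi^{K_{\sigma,n}}$ is a resolution of $\pi$.
\end{theorem}

We shall need a combinatorial substitute for balls. For an integer $R\ge0$, write $\sigma\sim_R\tau$ if
\[\varpi^R\frk g_{\sigma,0+}\subseteq\frk g_{\tau,0}\quad\text{and}\quad\varpi^R\frk g_{\tau,0+}\subseteq\frk g_{\sigma,0}.\]
This relation is symmetric and invariant, and any two simplices are related for large $R$. Let $\BB_R(\sigma)$ be the union of the open simplices $\tau\sim_R\sigma$. The first condition says that certain vectors lie in $\frk g_{\tau,0}$. By duality, the second says that certain covectors lie in $\frk g^*_{\tau,0}$. So $\BB_R(\sigma)$ is a convex subcomplex. It is finite, because in any apartment containing $\sigma$ the two conditions bound the values of all the roots.

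\section{A Character Formula for the Indicator}

Let $\widetilde G=G\theta/\Lambda$, with the conjugation action of $\bar G$ and the Haar measure transported from $\bar G$. We call a quasi-character \textbf{adapted} if it is invariant under translation by $\Lambda'$. In this case $\delta\mapsto\Theta(\delta^2)$ is a class function on $\widetilde G$.

Call $\delta\in\widetilde G$ \textbf{elliptic} if $\delta^2$ is strongly regular and the centralizer of $\delta$ in $\bar G$ is compact. The group $\bar G$ acts properly on the open set $\widetilde G_\el$ of elliptic elements. For a class function $\Phi$ put
\[\int_\el\Phi=\int_{\widetilde G_\el}\Phi(\delta)f(\delta)d\delta,\qquad\text{where }f\geq0\text{ and }\int_{\bar G}f(g^{-1}\delta g)dg=1\text{ for all }\delta\in\widetilde G_\el.\]
This depends neither on $f$ nor on the Haar measure.

For semi-simple $\delta$ let $D(\delta)=|\det(1-\Ad\delta\mid\frk g/\frk g_\delta)|$. Over $\bar F$, the map $\Ad\delta$ exchanges the two copies of $\frk h$ in $\frk g$. Hence, for regular $\delta$,
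\begin{equation}\label{eq:disc}
D(\delta)=|2|^{\rk\bd H}D^G(\delta^2)^{1/2}.
\end{equation}
By the Weyl integration formula, $\int_\el$ is a finite sum of integrals over cosets of compact groups, with density $D(\delta)$. So $\int_\el\Theta(\delta^2)$ converges absolutely for every adapted $\Theta$.

\begin{theorem}\label{thm:ind}
Let $\pi$ be a discrete series on which $\Lambda'$ acts trivially. Then
\[\eps(\pi)=\int_\el\Theta_\pi(\delta^2).\]
Moreover, $\int_\el1=1$.
\end{theorem}

The rest of this section is devoted to the proof.

\subsection{The Indicator as a Lefschetz Number}

Let $\Theta$ be an adapted quasi-character, and $\varphi$ a locally constant class function on $\widetilde G$. Let $\Theta_{\sigma,n}(g)$ be the average of $\Theta$ over $gK_{\sigma,n}$, and let $\widetilde G_\sigma$ be the set of elements of $\widetilde G$ fixing $\sigma$. Put
\[\nu_n(\Theta,\varphi)=\sum_{\sigma\in\bar G\backslash\BB}\frac{(-1)^\sigma}{\vol(\bar G_\sigma)}\int_{\widetilde G_\sigma}\varphi(\delta)\Theta_{\sigma,n}(\delta^2)d\delta ,\]
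where the sum is over orbits of simplices.

\begin{lemma}\label{lem:lef}
For $\pi$ as in Theorem~\ref{thm:ind} and large $n$, we have $\eps(\pi)=\nu_n(\Theta_\pi,1)$. Also $\nu_n(1,1)=1$.
\end{lemma}

\begin{proof}
Let $V=\pi\otimes\pi^\theta$. It is a representation of $\bar G\rtimes\langle\theta\rangle$, where $\theta$ acts by exchanging the two factors. The trace of $\theta$ on $\HH_0(\bar G,V)$ is $\eps(\pi)$. For $i>0$, the dual of $\HH_i(\bar G,V)$ is $\Ext^i(\pi,(\pi^\theta)^\vee)$, taken among representations with a fixed character of $\Lambda$. It vanishes, since there are no higher extensions between discrete series \cite{Mey06}.

The homology of $V$ is computed by the coinvariants of the chain complex of $\BB$ with constant coefficients $V$. By Theorem~\ref{thm:SS}, the subcomplex with coefficients $\pi^{K_{\sigma,n}}\otimes\pi^\theta$ is also a projective resolution of $V$. Since $K_{\sigma,n}$ fixes $\sigma$, it has the same coinvariants as the $\theta$-stable subcomplex with coefficients
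\[V_\sigma=\pi^{K_{\sigma,n}}\otimes(\pi^\theta)^{K_{\sigma,n}}.\]
Thus $\eps(\pi)$ is the alternating sum of the traces of $\theta$ on the finite dimensional complex $\bigoplus_{\sigma\in\bar G\backslash\BB}(V_\sigma)_{\bar G_\sigma}$.

An orbit contributes only if $\widetilde G_\sigma\neq\emptyset$. Its contribution is then $(-1)^\sigma$ times the average of $\tr(\delta\mid V_\sigma)$ over $\widetilde G_\sigma$. The element $\delta=g\theta$ acts by $v\otimes w\mapsto\pi(g)w\otimes\pi(\theta(g))v$. Its trace is therefore
\[\tr\big(\pi(\delta^2)\mid\pi^{K_{\sigma,n}}\big)=(\Theta_\pi)_{\sigma,n}(\delta^2).\]
This proves the first claim. Similarly, $\nu_n(1,1)$ is the Lefschetz number of $\theta$ on $\bar G\backslash\BB$. This space is the quotient of a closed chamber by a finite group, so the number is $1$.
\end{proof}

Theorem~\ref{thm:ind} now follows from the next proposition.

\begin{proposition}\label{prop:main}
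For every $\Theta$ and $\varphi$ as above, and all large $n$,
\[\nu_n(\Theta,\varphi)=\int_\el\varphi(\delta)\Theta(\delta^2).\]
\end{proposition}

\subsection{Descent}

Fix a semi-simple $\delta_0\in G\theta$ which has a fixed point in $\BB$, and put $\gamma_0=\delta_0^2$. Let $L$ be the centralizer of $\delta_0$ in $\bar G$. The centralizer of $\delta_0$ in $\bd G$ is reductive, and the image of its $F$-points has finite index in $L$. The group $L$ centralizes $\gamma_0$: if $g\delta_0g^{-1}=a\delta_0$ with $a\in\Lambda$, then $\gamma_0$ is conjugate to $a\theta(a)\gamma_0$, which forces $a\theta(a)=1$.

Let $\frk m$ be the centralizer of $\gamma_0$ in $\frk g$. Then $\Ad\delta_0$ is a semi-linear involution of $\frk m$ with fixed space $\frk l$, so
\[\frk m=\frk l\otimes_FE .\]
Let $\mu$ be the measure on $\frk m^*$ given by \eqref{eq:germ} at $\gamma_0$. It is $L$-invariant.

Write $\frk l=\frk z\oplus\frk l'$, where $\frk z$ is the center and $\frk l'$ is the derived algebra. Let $\omega\subseteq\frk l$ be the sum of a small $L$-stable lattice in $\frk z$ and the set of $Y'\in\frk l'$ such that all eigenvalues of $\ad Y'$ have absolute value at most a small constant. We use Harish-Chandra descent for twisted spaces (see \cite{Clo87}). For small $\omega$, the map $(g,Y)\mapsto g^{-1}\delta_0e^Yg$ induces a homeomorphism from $L\backslash(\bar G\times\omega)$ onto an open and closed subset $U\subseteq\widetilde G$. Its Jacobian is the constant $D(\delta_0)$. Every element of $\widetilde G$ whose semi-simple part is $\delta_0$ lies in $U$.

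Assume that $\varphi$ is supported in $U$, and write $\varphi(Y)$ for $\varphi(\delta_0e^Y)$. Since $(\delta_0e^Y)^2=\gamma_0e^{2Y}$, we get
\begin{equation}\label{eq:ell}
\int_\el\varphi(\delta)\Theta(\delta^2)=D(\delta_0)\int_{\omega_\el/L}\varphi(Y)\hat\mu(2Y).
\end{equation}
Here $\omega_\el$ is the set of regular $Y\in\omega$ with compact centralizer in $L$. The measure is the quotient of $dY$ by the Haar measure of $L$ which corresponds to $dY$ under the exponential. We now bring $\nu_n$ to a similar form.

\begin{definition}
A \textbf{truncation} on $\omega$ is a family of convex subcomplexes $C(Y,\xi)\subseteq\BB$, possibly empty, indexed by $\omega\times\frk m^*$, such that:
\begin{enumerate}
\item[(a)] $C(lY,l\xi)=lC(Y,\xi)$ for $l\in L$.
\item[(b)] Each set $S_\sigma=\{(Y,\xi):\sigma\subseteq C(Y,\xi)\}$ is compact and open. Modulo $L$, it is non-empty for only finitely many $\sigma$.
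\item[(c)] $C(Y,0)\neq\emptyset$ for all $Y\in\omega$.
\end{enumerate}
\end{definition}

For a locally constant compactly supported function $f$ on $\frk l\times\frk m^*$, and for a truncation $C$, put
\[I_n(f)=\iint f(Y,\varpi^{2n}\xi)\,\psi(\langle\xi,2Y\rangle)\,d\mu(\xi)\,dY,\qquad
J_n(C,\varphi)=\sum_{\sigma\in L\backslash\BB}\frac{(-1)^\sigma}{\vol(L_\sigma)}I_n(\varphi\cdot1_{S_\sigma}).\]

\begin{lemma}\label{lem:desc}
There is a truncation $C$ such that $\nu_n(\Theta,\varphi)=D(\delta_0)J_n(C,\varphi)$ for large $n$.
\end{lemma}

\begin{proof}
Integrating over $U$ in the coordinates above gives
\begin{equation}\label{eq:unf}
\nu_n(\Theta,\varphi)=D(\delta_0)\sum_{\sigma\in L\backslash\BB}\frac{(-1)^\sigma}{\vol(L_\sigma)}\int_{\{Y\in\omega\,:\,\delta_0e^Y\sigma=\sigma\}}\varphi(Y)\,\Theta_{\sigma,n}(\gamma_0e^{2Y})\,dY .
\end{equation}
The sets $U\cap\widetilde G_\sigma$ are compact. Hence only finitely many terms occur, and each domain of integration is compact and open.

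Let $\frk r$ be the image of $\Ad\gamma_0-1$. For $\omega$ small and $Y\in\omega$, the map $\frk r\times\frk m\to G$ given by $(X,Z)\mapsto e^X\gamma_0e^Ze^{-X}$ is a local isomorphism at $(0,2Y)$. So for $X\in\frk g$ near $0$, the element $\gamma_0e^{2Y}e^X$ is conjugate to $\gamma_0e^{\beta_Y(X)}$, where $\beta_Y$ is analytic and $\beta_Y(0)=2Y$. The differential $a_Y:\frk g\to\frk m$ of $\beta_Y$ at $0$ is the projection along $\frk r$, followed by the inverse of the differential of $\exp$ at $2Y$. It is surjective, and depends analytically and $L$-equivariantly on $Y$.

A submersion sends the normalized Haar measure of a deep enough dilate of a lattice to the same measure as its linearization does. So for large $n$, uniformly for $Y$ in a compact set, $\Theta_{\sigma,n}(\gamma_0e^{2Y})$ is the average of $\hat\mu$ over $2Y+a_Y(\frk g_{\sigma,2n+})$. That is,
\[\Theta_{\sigma,n}(\gamma_0e^{2Y})=\int_{\{\xi\,:\,\varpi^{2n}\xi\circ a_Y\in\frk g^*_{\sigma,0}\}}\psi(\langle\xi,2Y\rangle)\,d\mu(\xi).\]
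The required formula therefore holds with
\[C(Y,\xi)=\{x\in\BB:\ \delta_0e^Yx=x,\ \ \xi\circ a_Y\in\frk g^*_{x,0}\}.\]
These sets are convex subcomplexes, and (a) is clear. Property (b) follows from the remarks after \eqref{eq:unf} and the surjectivity of $a_Y$. Finally, $\delta_0e^Y$ generates a relatively compact group modulo $\Lambda$. It therefore has a fixed point, which gives (c).
\end{proof}

\subsection{Independence of the Truncation}

Call a pair $(Y,\xi)\in\frk l\times\frk m^*$ \textbf{stationary} if $\xi$ is nilpotent, $\xi|_{\frk l}=0$ and $\ad^*(Y)\xi=0$. The stationary pairs form a closed set.

\begin{lemma}\label{lem:phase}
If $f$ vanishes on the stationary pairs, then $I_n(f)=0$ for large $n$.
\end{lemma}

\begin{proof}
We may assume $\mu=\mu_k$. Then $I_n(f)$ is a multiple of
\[\iint f(Y,\xi)\,\psi(\varpi^{-2n}\langle\xi,2Y\rangle)\,d\mu(\xi)\,dY.\]
Only nilpotent $\xi$ matter. For these write $f=f_1+f_2$, where $\xi|_{\frk l}\neq0$ on the compact support of $f_1$, and $\ad^*(Y)\xi\neq0$ on that of $f_2$.

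The function $f_1$ is invariant under translation of $Y$ by a lattice. For large $n$ the phase is a non-trivial character of this lattice, so the integral over $Y$ vanishes.

The function $f_2$ and the measure $\mu$ are invariant under $\xi\mapsto e^X\xi$, for $X$ in a small lattice $\mathcal L\subseteq\frk m$. If $\mathcal L$ is small enough, then for $X\in\varpi^n\mathcal L$ this substitution multiplies the phase by $\psi(\varpi^{-2n}\langle\ad^*(X)\xi,2Y\rangle)$. Indeed, the terms of higher order in $X$ lie in the kernel of $\psi$. For large $n$ this factor is a non-trivial character of $\varpi^n\mathcal L$, at every point of the support of $f_2$. Averaging over $X$ gives $0$.
\end{proof}

\begin{lemma}\label{lem:contr}
If $C$ is a truncation and $(Y,\xi)\in\omega\times\frk m^*$ is stationary, then $C(Y,\xi)\neq\emptyset$.
\end{lemma}

\begin{proof}
Identify $\frk m^*$ with $\frk m$ by the trace to $F$ of the $E$-linear extension of a non-degenerate invariant form on $\frk l$. Then $\xi=jX$, where $j\in E$ has trace zero and $X\in\frk l$ is nilpotent and commutes with $Y$. Let $Y=Y_s+Y_n$ be the Jordan decomposition. The elements $X$ and $Y_n$ lie in the reductive centralizer of $Y_s$.

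A Jacobson--Morozov cocharacter for $Y_n$ in this centralizer contracts $Y_n$ to $0$. Since $X$ commutes with $Y_n$, it has only non-negative weights, so it tends to a nilpotent element $X_0$. A Jacobson--Morozov cocharacter for $X_0$ then contracts $X_0$. So $(Y_s,0)$ lies in the closure of the $L$-orbit of $(Y,\xi)$. By (c), it lies in one of the open sets $S_\sigma$. The claim now follows from (a).
\end{proof}

\begin{proposition}\label{prop:indep}
For any two truncations $C$ and $C'$, we have $J_n(C,\varphi)=J_n(C',\varphi)$ for large $n$.
\end{proposition}

\begin{proof}
Let $S_\sigma$ and $S'_\tau$ be the sets attached to $C$ and $C'$. The stationary pairs in $S_\sigma$ form a compact set. By Lemma~\ref{lem:contr} it is covered by finitely many of the open sets $S'_\tau$. By (a) and (b), we can therefore choose $R$ such that, for every $\sigma$ and every stationary $(Y,\xi)\in S_\sigma$, the complex $C'(Y,\xi)$ meets $\BB_R(\sigma)$. We require the same with $C$ and $C'$ exchanged.

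Consider the finite sum
\[\Sigma_n=\sum_{(\sigma,\tau)}\frac{(-1)^\sigma(-1)^\tau}{\vol(L_\sigma\cap L_\tau)}\,I_n(\varphi\cdot1_{S_\sigma\cap S'_\tau})\]
over the $L$-orbits of pairs with $\sigma\sim_R\tau$. Summing first over $\tau$, we get
\[\Sigma_n=\sum_{\sigma\in L\backslash\BB}\frac{(-1)^\sigma}{\vol(L_\sigma)}\,I_n(\varphi\cdot1_{S_\sigma}\cdot e_\sigma),\qquad e_\sigma=\sum_{\tau\sim_R\sigma}(-1)^\tau1_{S'_\tau}.\]
The value $e_\sigma(Y,\xi)$ is the Euler characteristic of the finite convex complex $C'(Y,\xi)\cap\BB_R(\sigma)$. It equals $1$ whenever this complex is non-empty. Hence $1_{S_\sigma}(1-e_\sigma)$ vanishes on the stationary pairs. By Lemma~\ref{lem:phase}, $\Sigma_n=J_n(C,\varphi)$ for large $n$. By symmetry, $\Sigma_n=J_n(C',\varphi)$ as well.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

We use induction on the maximal dimension of the centralizer of a semi-simple element in the support of $\varphi$, proving the statement for all $\Theta$ at once. Both sides involve only elements of $\widetilde G$ with a fixed point in $\BB$, and these are conjugate into a compact set. By a finite partition of unity we may assume that $\varphi$ is supported in a set $U$ as above, with $\delta_0$ in the support of the original $\varphi$.

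On $U$ we have $\Theta(\delta^2)=\sum_k\Theta_k(\delta^2)$, where $\Theta_k$ is an adapted quasi-character with expansion $\hat\mu_k$ at $\gamma_0$. For large $n$ the same holds for the averages in $\nu_n$. So we may assume that $\mu=\mu_k$.

\emph{Suppose that $\frk l$ is abelian.} Then $\hat\mu$ is a constant. Let $S\subseteq L$ be the image of the $F$-points of the connected centralizer of $\delta_0$. It is an abelian subgroup of finite index. In \eqref{eq:unf} we may sum over $S\backslash\BB$ and divide by $[L:S]$. For fixed $Y$, the resulting sum $\sum(-1)^\sigma/\vol(S_\sigma)$ runs over the $S$-orbits of simplices in the fixed set of $\delta_0e^Y$, which is contractible and cocompact under $S$.

If $S$ is compact, this sum is $1/\vol(S)$. Otherwise $S$ has a cocompact subgroup $\ZZ^r$ with $r>0$, which acts freely. The sum is then a multiple of the Euler characteristic of $\ZZ^r$, which is $0$. In both cases \eqref{eq:unf} agrees with \eqref{eq:ell}.

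\emph{Suppose that $\frk l$ is not abelian.} Put $\lambda=\varpi^2$. For $Z\in\frk z$ and $Y'\in\frk l'$ define
\[\varphi^\lambda(Z+Y')=\varphi(Z+\lambda^{-1}Y'),\qquad C^\lambda(Z+Y',\xi)=C(Z+\lambda^{-1}Y',\lambda\xi),\]
where $C$ is the truncation of Lemma~\ref{lem:desc}. The function $\varphi^\lambda$ is supported in a smaller set $\omega^\lambda\subseteq\omega$ of the same form as $\omega$. Both $C$ and $C^\lambda$ are truncations on $\omega^\lambda$.

Nilpotent elements of $\frk m^*$ vanish on $\frk z$, so the substitution $(Y',\xi)\mapsto(\lambda Y',\lambda^{-1}\xi)$ preserves the phase. Together with Proposition~\ref{prop:indep}, this gives for large $n$
\[J_n(C,\varphi^\lambda)=J_n(C^\lambda,\varphi^\lambda)=|\lambda|^dJ_n(C,\varphi),\qquad d=\dim\frk l'-k/2 .\]
The right hand side of \eqref{eq:ell} is multiplied by the same factor $|\lambda|^d$ when $\varphi$ is replaced by $\varphi^\lambda$. Since $\frk m=\frk l\otimes E$, we have $k\le2(\dim\frk l-\rk\frk l)$. Therefore
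\[d\ge\rk\frk l'>0 .\]

A locally constant invariant function takes the same value at $Y$ and at $Y_s$. So $\varphi-\varphi^\lambda$ vanishes wherever $Y_s$ is central. All the semi-simple elements in its support thus have centralizers of dimension less than $\dim\frk l$, and the proposition holds for $\varphi-\varphi^\lambda$ by induction. Both sides for $\varphi-\varphi^\lambda$ are $1-|\lambda|^d$ times the corresponding sides for $\varphi$. Since $|\lambda|^d\neq1$, the proposition holds for $\varphi$. \qed

\section{Cohomology and Norms}

In this section we compare the integrals in Theorems~\ref{thm:BP} and~\ref{thm:ind}.

\subsection{Counting Conjugacy Classes}

We use the following standard facts on Galois cohomology over $p$-adic fields \cite{Kot86,Bor98}. For a connected reductive group $\bd K$ with maximal torus $\bd T$:
\begin{itemize}
\item $\HH^1(F,\bd K_\sco)=1$, and there is a functorial bijection of $\HH^1(F,\bd K)$ with the torsion subgroup of the coinvariants $\pi_1(\bd K)_\Gamma$.
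\item The kernel of $\HH^1(F,\bd T)\to\HH^1(F,\bd K)$ is the image of $\HH^1(F,\bd T_\sco)$.
\item If $\bd T$ is elliptic, then this map is onto and $\HH^2(F,\bd T_\sco)=0$.
\end{itemize}

Let $\bd c=\bd H/\!/\bd H$, and let $\mathrm{ch}:G\to\bd c(E)$ be the quotient map. The stable classes of strongly regular elements of $G$ are its fibers. For $\delta\in G\theta$, the elements $\delta^2$ and $\theta(\delta^2)$ are conjugate, so $\mathrm{ch}(\delta^2)\in\bd c(F)$.

A strongly regular point $c\in\bd c(F)$ determines an $F$-torus $\bd T_c$, namely the centralizer of any geometric point of the conjugacy class, with its canonical $F$-structure. Call $c$ elliptic if $\bd T_c/\bd A_H$ is anisotropic. Over $\bar F$ we have $\bd G=\bd H\times\bd H$, and $\delta=(g_1,g_2)\theta$ has square $(g_1g_2,g_2g_1)$. It follows that
\[\bd X_c=\{\delta\in\bd G\theta:\mathrm{ch}(\delta^2)=c\}\]
is a single geometric conjugacy class, with stabilizer $\bd T_c$. In particular, $\delta$ is elliptic if and only if $\mathrm{ch}(\delta^2)$ is.

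Let $n_H(c)$ be the number of $H$-conjugacy classes in $H$ above $c$, and let $n_\theta(c)$ be the number of $G$-conjugacy classes in $X_c$. The non-emptiness criterion in the next proposition is due to Labesse \cite[\S2.5]{Lab99}. We include a proof.

\begin{proposition}\label{prop:count}
Let $c$ be elliptic. Then $c=\mathrm{ch}(\gamma)$ for some $\gamma\in H$, and
\[n_\theta(c)=\begin{cases}|\HH^1(\theta,G)|\cdot n_H(c)&\text{if the image of $\gamma$ in $H^\ab$ lies in }N(G^\ab),\\0&\text{otherwise.}\end{cases}\]
\end{proposition}

\begin{proof}
The fiber of $\bd H$ above $c$ is a homogeneous space of $\bd H_\sco$, whose stabilizer is an anisotropic torus. As $\HH^2$ of this torus vanishes, the fiber is the image of an $\bd H_\sco$-torsor. As $\HH^1(F,\bd H_\sco)=1$, it has a rational point $\gamma$.

Let $\bd T$ be the centralizer of $\gamma$ and $\bd R=\Res_{E/F}\bd T_E$. We have exact sequences
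\[1\to\bd T^1\to\bd R\xrightarrow{1+\theta}\bd T\to1,\qquad1\to\bd T\to\bd R\xrightarrow{1-\theta}\bd T^1\to1,\]
and similar ones for $\bd T_\sco$. The variety $\bd Y=\{y\in\bd R:y\theta(y)=\gamma\}$ is a $\bd T^1$-torsor. Its class is the coboundary $\partial\gamma\in\HH^1(F,\bd T^1)$.

Every geometric point of $\bd X_c$ has the form $g^{-1}y\theta g$ with $y\in\bd Y$. It is rational exactly when the cocycle $a_s=g\,s(g)^{-1}$, for $s\in\Gamma$, takes values in $\bd R$ and satisfies $y=a_s\,s(y)\,\theta(a_s)^{-1}$. So $X_c\neq\emptyset$ if and only if $\partial\gamma$ lies in the image under $1-\theta$ of the kernel of $\HH^1(F,\bd R)\to\HH^1(F,\bd G)$.

This kernel is the image of $\HH^1(F,\bd R_\sco)$. The latter group maps onto $\HH^1(F,\bd T^1_\sco)$, because $\HH^2(F,\bd T_\sco)=0$. Hence $X_c\ne\emptyset$ if and only if $\partial\gamma$ vanishes in $\HH^1(F,[\bd T^1_\sco\to\bd T^1])$. By the long exact sequence of
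\[1\to[\bd T^1_\sco\to\bd T^1]\to[\bd R_\sco\to\bd R]\to[\bd T_\sco\to\bd T]\to1,\]
this says that the image of $\gamma$ lies in $N(G^\ab)$.

Suppose now that $X_c\neq\emptyset$. Then $n_\theta(c)$ is the order of the kernel of $\HH^1(F,\bd T)\to\HH^1(F,\bd G)$, where $\bd T$ is embedded as the centralizer of a point of $X_c$. This embedding is geometrically conjugate to $\bd T\subseteq\bd H\subseteq\bd G$, so the two induce the same map on $\pi_1$. The map on cohomology is therefore the composite of homomorphisms
\[\HH^1(F,\bd T)\to\HH^1(F,\bd H)\to\HH^1(F,\bd G)=\HH^1(E,\bd H).\]
The first is onto, with kernel of order $n_H(c)$. The kernel of the second is $\HH^1(\theta,G)$, by inflation and restriction.
\end{proof}

\begin{corollary}\label{cor:comp}
For every stable adapted quasi-character $\Theta$,
\[\int_\el\Theta(\delta^2)=\sum_{\chi\in\XX}m_\chi(\Theta).\]
\end{corollary}

\begin{proof}
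In this proof, a constant is a positive number depending only on $\bd H$ and $E$.

We first remove the quotients by $\Lambda$ and $\Lambda'$. Let $G^1$ be the subgroup on which all rational characters of $\bd G$ have absolute value $1$. Let $\beta$ be the pull-back to $G$ of the characteristic function of a fundamental domain for $\Lambda'$ in $G/G^1$. It is a stable function.

Let $\rho_\theta$ be the quotient of the Haar measure on the elliptic elements of $G\theta$ by the action of $G/\Lambda^+$. Define $\rho_H$ similarly, for the elliptic elements of $H$ and the action of $H/\Lambda^+$. The group $\Lambda^+$ acts freely on the classes in $G\theta$, and $a\in\Lambda^+$ multiplies $\delta^2$ by $a^2$. The group $\Lambda^-$ acts through its quotient by squares, since $a^2\delta=a\delta a^{-1}$ for $a\in\Lambda^-$. Consequently
\[\int_\el\Theta(\delta^2)=2^{-\rk\Lambda^-}\!\int(\beta\Theta)(\delta^2)\,d\rho_\theta,\qquad m_\chi(\Theta)=2^{-\rk\Lambda^+}\!\int\beta\Theta\chi^{-1}\,d\rho_H .\]

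Let $c=\mathrm{ch}(\gamma)$ be elliptic and $\bd T=\bd T_c$. Use $Y\mapsto\mathrm{ch}(\gamma e^Y)$, with $Y\in\frk t$, as a coordinate near $c$. Each $H$-class above $c$ contributes
\[D^H(\gamma)\,dY/\vol(T/\Lambda^+)\]
to the push-forward of $\rho_H$ to $\bd c(F)$. Near a class $\delta$ in $X_c$, the measure $\rho_\theta$ is $D(\delta)\,dY/\vol(T/\Lambda^+)$ in the coordinate $\delta e^Y$. This element lies above $\mathrm{ch}(\gamma e^{2Y})$. By \eqref{eq:disc}, the class $\delta$ therefore makes the same contribution to the push-forward of $\rho_\theta$.

By Proposition~\ref{prop:count}, the push-forward of $\rho_\theta$ is a constant times that of $(\sum_{\chi\in\XX}\chi^{-1})\rho_H$. This proves the identity up to a constant. Taking $\Theta=1$, and using \eqref{eq:EP} and Theorem~\ref{thm:ind}, we see that the constant is $1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

Decompose $\sum a_i\Theta_{\pi_i}$ according to the character by which $\Lambda'$ acts. Translation by the center preserves stability, so each component is stable. If $\Lambda'$ acts non-trivially on $\pi$, then $\eps(\pi)=0$ and $m(\pi,\chi)=0$ for all $\chi\in\XX$. For the remaining component, combine Theorem~\ref{thm:ind}, Corollary~\ref{cor:comp} and Theorem~\ref{thm:BP}. \qed

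\medskip
Corollary~\ref{cor:A} follows at once: $\sum_\chi m(\pi,\chi)$ is a sum of non-negative integers, and it equals $\eps(\pi)\in\{0,\pm1\}$.

\begin{example}
For $\bd H=GL_n$ every discrete series is stable, and $\XX=\{1,\eta\circ\det\}$, where $\eta$ is the quadratic character of $E/F$. We recover the dichotomy of \cite{Kab04,AKT04}: a conjugate self-dual discrete series is distinguished with respect to exactly one of the two characters. For any $\bd H$ the Steinberg representation is stable and satisfies $\pi^\theta\cong\pi^\vee$. So it is distinguished with respect to exactly one $\chi\in\XX$, with multiplicity one, in agreement with \cite{BP18}.
\end{example}

\section{Systems of Packets}

By the Langlands classification, every irreducible representation $\pi$ of $G$ is a quotient of a normalized induction $\Ind_P^G(\tau\otimes\nu)$. Here $P=MU$ is a parabolic subgroup, $\tau$ is a discrete series of $M$, and $\nu$ is a positive unramified character of $M$ lying in the closed dominant chamber of $P$. The triple $(M,\tau,\nu)$ is unique up to conjugation. We call it the \textbf{discrete support} of $\pi$. The discrete supports of $\pi^\theta$ and $\pi^\vee$ are $(\theta(M),\tau^\theta,\nu^\theta)$ and $(M,\tau^\vee,\nu^{-1})$.

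\begin{definition}\label{def:pack}
A \textbf{system of packets} is a partition of the discrete series of each Levi subgroup of $G$ into sets, called packets, such that:
\begin{enumerate}
\item[(P1)] Conjugation by $G$, the involution $\theta$ and the contragredient send packets to packets.
\item[(P2)] Every discrete series $\tau$ lies in a finite subset $\Pi$ of its packet such that $\sum_{\tau'\in\Pi}a_{\tau'}\Theta_{\tau'}$ is stable, for some numbers $a_{\tau'}>0$.
\end{enumerate}
Two irreducible representations of $G$ are in the same packet if they have discrete supports $(M,\tau,\nu)$ and $(M,\tau',\nu)$ with $\tau$ and $\tau'$ in the same packet.
\end{definition}

Fix a prime $\ell\ne p$ and an isomorphism $\bar{\mathbb Q}_\ell\cong\CC$. Fargues and Scholze \cite[Theorem I.9.6]{FS21} attach a semi-simple $L$-parameter $\phi_\pi$ to every irreducible representation of a $p$-adic reductive group. The construction is compatible with isomorphisms, twists, central characters, contragredients and parabolic induction. In particular, $\phi_\pi$ depends only on the cuspidal support of $\pi$.

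\begin{theorem}\label{thm:FS}
The partition of the discrete series according to $\phi_\tau$ is a system of packets.
\end{theorem}

The use of Hecke operators to prove stability is due to Fu \cite{Fu24} and Hansen \cite{Han}, and the use of formal degrees goes back to Shahidi \cite{Sha90}. We give the argument because we need a combination which is both finite and positive.

\begin{proof}
Property (P1) follows from the compatibilities just listed. We prove (P2) for a discrete series $\tau$ of an arbitrary connected reductive $p$-adic group $M$. A class function is called stable on the elliptic set if it is constant on the stable classes of elliptic strongly regular elements.

\emph{Step 1.} Let $r$ be a large integer, and let $\Sigma$ be the finite set of discrete series of depth at most $r$ with the same central character as $\tau$. We may assume that $\tau\in\Sigma$.

Since $\exp$ maps $\frk m_{x,r+}$ onto $M_{x,r+}$ for all $x$, the Bernstein projector to depth at most $r$ is given by a stable distribution \cite[\S1]{BKV16}. Hence so is its component with the given central character. By the Plancherel formula this component is an integral of tempered characters. Properly induced characters vanish on the elliptic set. So the restriction of this component to the elliptic set is
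\[\Theta=\sum_{\tau'\in\Sigma}d(\tau')\Theta_{\tau'},\]
and $\Theta$ is stable on the elliptic set.

\emph{Step 2.} Let $V$ be the adjoint representation of the dual group on its derived Lie algebra. Its weights are zero and the coroots of $M$. The associated Hecke operator of \cite{FS21}, restricted to the trivial bundle, is an endomorphism $T_V$ of the Grothendieck group of representations of $M$ of finite length. It commutes with excursion operators, so all the constituents of $T_V\pi$ have parameter $\phi_\pi$.

Let $g$ be elliptic and strongly regular, with centralizer $\bd T$. The conjugacy classes in its stable class form a torsor under the kernel of $\HH^1(F,\bd T)\to\HH^1(F,\bd M)$. This kernel is the image of the coroot lattice in $X_*(\bd T)_\Gamma$. Let $g_\lambda$ denote the translate of the class of $g$ by an element $\lambda$ of the coroot lattice. By \cite[Theorem 6.5.2]{HKW22},
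\[\Theta_{T_V\pi}(g)=\sum_\lambda\dim V[\lambda]\cdot\Theta_\pi(g_\lambda).\]
The weights of $V$ generate the coroot lattice. By the maximum principle on each of these finite torsors, a virtual character $\Theta'$ is stable on the elliptic set if and only if $(T_V-\dim V)\Theta'$ vanishes there.

\emph{Step 3.} Write $\Theta=\sum_\phi\Theta_\phi$ according to parameters, and put $\Delta_\phi=(T_V-\dim V)\Theta_\phi$. By Steps 1 and 2, $\sum_\phi\Delta_\phi$ vanishes on the elliptic set. The virtual characters $\Delta_\phi$ involve disjoint sets of cuspidal supports. They are therefore orthogonal for the Euler--Poincar\'e pairing, which is the $L^2$ inner product of characters on the elliptic set \cite{SS97,Bez98}. Thus each $\Delta_\phi$ vanishes on the elliptic set, and each $\Theta_\phi$ is stable there.

A combination of discrete series characters which is stable on the elliptic set is stable (\cite[Theorems 6.1, 6.2]{Art96}, see also \cite[Ch.~XI]{MW16}). So $\Theta_{\phi_\tau}$ is the combination required in (P2).
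\end{proof}

\section{Applications to Representation Theory}

We now prove Theorem~\ref{thm:B}. A $\theta$-stable Levi subgroup of $G$ has the form $M=\bd M_0(E)$, for a connected reductive $F$-subgroup $\bd M_0\subseteq\bd H$. So $(M,M^\theta)$ is again a Galois pair. By functoriality of $N$, each $\chi\in\XX$ restricts to an element of the corresponding group for $\bd M_0$.

\subsection{Reduction to Discrete Series}

The next proposition rests on the geometric lemma for symmetric pairs \cite{LR03,Off17}. For $GL_n$ compare \cite{Gur15}.

\begin{proposition}\label{prop:red}
Let $\pi$ be irreducible, with $m(\pi,\chi)\ne0$ for some $\chi\in\XX$. Then $\pi$ has a discrete support $(M,\tau,\nu)$ such that
\[\theta(M)=M,\qquad\nu^\theta=\nu^{-1},\qquad\Hom_{M^\theta}(\tau,\chi)\neq0 .\]
\end{proposition}

\begin{proof}
For an algebraic subgroup $S$, let $\Delta_S$ be the absolute value of the determinant of the adjoint action on its Lie algebra. We have $\Hom_H(\Ind_P^G(\tau\otimes\nu),\chi)\ne0$. The group $H$ has finitely many orbits on $P\backslash G$, and one of them supports a non-zero functional. After conjugating $(P,M,\tau,\nu)$ we may therefore assume that
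\begin{equation}\label{eq:orb}
\Hom_{P\cap H}(\tau\otimes\nu\Delta_P^{1/2},\chi\Delta_{P\cap H})\ne0 .
\end{equation}

The group $P\cap\theta(P)$ comes from an $F$-subgroup of $\bd H$, and contains a maximal $F$-torus $\bd T$ of $\bd H$. Choose $M$ to contain $\bd T(E)$. Then $L=M\cap\theta(M)$ is a $\theta$-stable Levi subgroup, and $P\cap\theta(P)=L\ltimes R$ with
\[R=(M\cap\theta(U))\,(U\cap\theta(M))\,(U\cap\theta(U)).\]
The group $Q=L\ltimes(M\cap\theta(U))$ is a parabolic subgroup of $M$. The group $R^\theta$ projects onto its unipotent radical, as one sees on Lie algebras from the elements $X+\theta(X)$.

Let $\bar U$ be opposite to $U$. The involution $\theta$ sends $U\cap\theta(\bar U)$ to its opposite, so $L^\theta$ acts on its Lie algebra with determinant of absolute value $1$. Hence on $L^\theta$ we have
\[\Delta_{P\cap H}=\Delta_{P\cap\theta(P)}^{1/2}=\Delta_Q^{1/2}\Delta_P^{1/2}.\]
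So \eqref{eq:orb} gives
\[\Hom_{L^\theta}(r_Q(\tau)\otimes\nu,\chi)\neq0,\]
where $r_Q$ is the normalized Jacquet functor. The same then holds for an irreducible subquotient of $r_Q(\tau)$. Let $\beta$ be the real part of its central exponent.

We write real exponents additively. We view them in $X^*(\bd T)\otimes\mathbb R$, which carries an inner product invariant under the Weyl group and under $\Gamma$. Since $\chi$ is unitary, $\nu+\beta$ is trivial on the $\theta$-fixed part of the center of $L$. That is,
\begin{equation}\label{eq:exp}
(\nu+\theta\nu)+(\beta+\theta\beta)=0 .
\end{equation}

If $L=M$ then $\beta=0$. Otherwise, by Casselman's criterion, $\beta$ is a non-zero combination with non-negative coefficients of the roots of the split center of $L$ in $M\cap\theta(U)$. Then $\theta\beta$ is such a combination of the roots in $U\cap\theta(M)$. In either case $(\beta,\nu)=0$, and $(\theta\beta,\nu)\geq0$ because $\nu$ is dominant. Pairing \eqref{eq:exp} with $\nu$ gives
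\[\tfrac12\|\nu+\theta\nu\|^2+(\theta\beta,\nu)=0 .\]
Hence $\theta\nu=-\nu$, and so $\beta+\theta\beta=0$. All the roots involved occur in the unipotent radical of the parabolic subgroup $QU$, so they lie in an open half-space. This forces $\beta=0$, and therefore $L=M$.

Thus $\theta(M)=M$ and $r_Q(\tau)=\tau$. Finally, $\nu$ is a positive character with $\nu^\theta=\nu^{-1}$, so it is trivial on $M^\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Let $(M,\tau,\nu)$ be as in Proposition~\ref{prop:red}. Choose $\Pi$ and $a_{\tau'}>0$ for $\tau$ as in (P2), and apply Theorem~\ref{thm:A} to the Galois pair $(M,M^\theta)$. All the terms on the left hand side are non-negative, and the term of $(\tau,\chi)$ is positive. Hence $\eps(\tau')\neq0$ for some $\tau'\in\Pi$, so that
\[(\tau')^\theta\cong(\tau')^\vee .\]

By (P1), $\tau^\theta$ is in the packet of $(\tau')^\theta$, and $\tau^\vee$ is in the packet of $(\tau')^\vee$. So $\tau^\theta$ and $\tau^\vee$ lie in the same packet. The discrete supports of $\pi^\theta$ and $\pi^\vee$ are $(M,\tau^\theta,\nu^{-1})$ and $(M,\tau^\vee,\nu^{-1})$. This proves the first assertion.

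The second follows from Theorem~\ref{thm:FS} and the compatibility of Fargues--Scholze parameters with twists and parabolic induction. \qed

\end{document}
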